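\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\parag}[1]{\vspace{2mm}

\noindent{\bf #1} }

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\mc{\mathcal}
\def\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title{On sets of orthogonal exponentials on smooth convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a set $A$ of mutually orthogonal exponentials on any planar convex body with smooth, positively curved boundary satisfies $|A\cap[-R,R]^2|\lesssim_\eps R^{\eps}$. This is best possible: every growth rate $R^{o(1)}$ is attained by bodies arbitrarily close to the disk. Zakharov's bound $R^{3/5+\eps}$ and the recent bound $R^\eps$ of Binyamini, Kiro, Kozma and Pila concern the disk, while for general symmetric bodies the known bound was $R$. We also determine the optimal exponent in every dimension. The main new ingredient is a lower bound for the rank of distance matrices which uses only curvature.
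\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$, $d\ge2$, be a convex body. We say that $A\subset\R^d$ is \emph{orthogonal} for $K$ if the functions $\{e^{2\pi i x\cdot a}\}_{a\in A}$ are pairwise orthogonal in $L^2(K)$, that is,
\[
\widehat 1_K(a-a')=\int_K e^{-2\pi i x\cdot(a-a')}\,dx=0\qquad\text{for all }a\ne a'\in A.
\]
How many points can such a set have in the cube $[-R,R]^d$?

The problem goes back to Fuglede \cite{F74,F01}, who proved that orthogonal sets for a ball are finite and conjectured that they have at most $d+1$ points. For the disk, Iosevich and Jaming \cite{IJ} obtained the bound $|A\cap[-R,R]^2|\lesssim R$. This was lowered to $R^{2/3}$ by Iosevich and Kolountzakis \cite{IK} and to $R^{3/5+\eps}$ by Zakharov \cite{Z}. Recently Binyamini, Kiro, Kozma and Pila \cite{BKKP} proved the bound $R^\eps$ for the ball in every dimension, and a polylogarithmic bound in odd dimensions. Their proof rests on the o-minimality of functions related to Bessel functions and on an Ax--Schanuel theorem for Bessel's equation, so it is specific to the ball.

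Much less is known for other bodies. Call $K$ a \emph{smooth body} if its boundary is $C^\infty$ and has everywhere positive Gaussian curvature. Iosevich and Rudnev \cite{IR} showed that orthogonal sets for a symmetric smooth body are finite if $d\not\equiv1\pmod 4$, and can be infinite otherwise. For symmetric smooth bodies with $d\not\equiv1\pmod4$, the best quantitative bound we know of is $R^{d-1}$, from \cite{IJ}. That paper also points out that arbitrarily large orthogonal sets had not been ruled out. We find the correct exponent, with no symmetry assumption.

\begin{theorem}\label{thm}
Let $K\subset\R^d$ be a smooth body and let $A$ be orthogonal for $K$. Then for any $R\ge1$ and $\eps>0$ we have
\[
|A\cap[-R,R]^d|\lesssim_{K,\eps}
\begin{cases}
R^{\eps}&\text{if $d\not\equiv1\pmod4$ or $K$ is a ball},\\
R^{1+\eps}&\text{otherwise}.
\end{cases}
\]
\end{theorem}

One might hope that for $d\not\equiv 1\pmod 4$ the true bound is a constant depending on $K$, or at least a power of $\log R$. This is false, and the first bound cannot be improved at all.

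\begin{theorem}\label{thm2}
Let $d\ge2$ and let $\psi:[1,\infty)\to[1,\infty)$ be a non-decreasing function with $\psi(R)=R^{o(1)}$. There is a symmetric smooth body $K\subset\R^d$, as close to the unit ball in the $C^\infty$ topology as we like, which for every large $R$ has an orthogonal set $A\subset[-R,R]^d$ with $|A|\ge\psi(R)$.
\end{theorem}

The exponent $1$ in the second bound is also sharp, as was known from \cite{IR}. For example, let $d=4l+1$ and
\[
K=\{(x,y)\in[-1,1]\times\R^{4l}:\ |y|^2\le\cos(\pi x/2)\}.
\]
The sections of this smooth body have volume proportional to $(1+\cos\pi x)^l$, so $(l+1)\Z\times\{0\}$ is orthogonal for $K$.

For the ball itself, Theorem \ref{thm} gives a new proof of the bound $R^\eps$ from \cite{BKKP} but not a smaller bound, and we do not settle Fuglede's conjecture on $d+1$ points. Theorem \ref{thm2} shows that any improvement on $R^{o(1)}$, even for the disk, must use more than smoothness and curvature.

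Let us outline the proof of Theorem \ref{thm}. There is a smooth function $\Phi$, close to a norm, such that $\Phi(a-a')$ is an integer for distant $a,a'\in A$. If $S,T\subset A$ are small clusters far from each other, then the integer matrix $(\Phi(a-a'))_{a\in S,a'\in T}$ has bounded rank. This is a form of the determinant method of Bombieri and Pila \cite{BP}, which also underlies \cite{BKKP} and the work of Greenfeld, Iliopoulou and Peluse \cite{GIP} on integer distance sets. We contradict this rank bound in one of two ways.
\begin{itemize}
\item[(i)] If many points of $A$ fill out a surface of dimension at least two, then curvature forces the rank to be large. A transversal second derivative of a norm behaves like the kernel $1/(\tau-\tau')$ along a secant line, and this kernel has infinite rank.
\item[(ii)] If many points of $A$ lie along a curve, then after a change of signs the kernel is essentially smooth across the diagonal, so the rank bound holds with $S=T$. For $d\not\equiv1\pmod4$ this is impossible modulo $2$, in the spirit of the theorem of Graham, Rothschild and Straus \cite{GRS} on odd distances.
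\end{itemize}
The two cases are linked by an induction on the dimension of a semialgebraic set near which the points lie. We parametrize such sets by the Yomdin--Gromov lemma, as Pila and Wilkie do in \cite{PW}, and we choose the scale by the maximization argument of \cite{Z}. Theorem \ref{thm2} is proved by perturbing the ball in each of the relevant directions separately. For the related observation that suitable norms admit arbitrarily many points with odd distances, see \cite{GKS}.

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le cY$ for a constant $c$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $K$ and on the parameters that have been fixed.

\section{Preliminaries}

Let $K$ be a smooth body with support function $h$, and put $\phi(\xi)=4(h(\xi)+h(-\xi))$. This is a norm, and it is smooth away from the origin. Its Hessian $H(\xi)$ is homogeneous of degree $-1$. Since $K$ is positively curved,
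\begin{equation}\label{eq:hess}
H(\xi)[f,f]>0\qquad\text{whenever $f$ is not parallel to $\xi$}.
\end{equation}

Let $\kappa(\xi)$ be the Gaussian curvature at the boundary point with outer normal $\xi$. The divergence theorem and the method of stationary phase (see \cite{Herz}, \cite[\S7.7]{Hor}, \cite[\S1.2]{Sogge}) give, for $|\xi|\ge1$,
\begin{equation}\label{eq:sp}
\begin{gathered}
\widehat1_K(\xi)=e^{-2\pi ih(\xi)}b(\xi)+e^{2\pi ih(-\xi)}\overline{b(-\xi)},\\
b(\xi)=\frac{e^{\pi i(d+1)/4}\,(1+b_1(\xi))}{2\pi\,\kappa(\xi)^{1/2}\,|\xi|^{(d+1)/2}},\qquad |\partial^\alpha b_1(\xi)|\lesssim_\alpha|\xi|^{-1-|\alpha|}.
\end{gathered}
\end{equation}
Here the rapidly decreasing remainder has been absorbed into $b_1$. The bounds are uniform over bodies whose support functions are bounded in $C^\infty(S^{d-1})$ and whose principal curvatures are bounded above and below by positive constants. Note also that orthogonal sets are $c$-separated for some $c=c(K)>0$, because $\widehat1_K(0)>0$.

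\begin{lemma}\label{lem:zeros}
There is a smooth even real function $\sigma$, defined for large $|\xi|$, with $|\partial^\alpha\sigma(\xi)|\lesssim_\alpha|\xi|^{-1-|\alpha|}$, such that $\Phi=\phi+\sigma$ satisfies
\[
\Phi(\xi)\in d-1+4\Z\qquad\text{at every large zero $\xi$ of }\widehat1_K .
\]
If $K$ is a ball then $\sigma(\xi)\sim|\xi|^{-1}$ at every large zero.
\end{lemma}

\begin{proof}
Take $\sigma(\xi)=-\frac2\pi\big(\arg(1+b_1(\xi))+\arg(1+b_1(-\xi))\big)$. The arguments of the two terms in \eqref{eq:sp} differ by $\frac\pi2(\Phi(\xi)-d-1)$, and at a zero this is an odd multiple of $\pi$.

For the last claim we may take the unit ball, so that $\phi(\xi)=8|\xi|$ and the zeros are given by $J_{d/2}(2\pi|\xi|)=0$. By McMahon's expansion \cite[\S10.21(vi)]{DLMF}, at the $n$-th zero
\[
8|\xi|=4n+d-1-\frac{d^2-1}{2\pi^2n}+O(n^{-2}).
\]
Hence $\sigma(\xi)=\frac{d^2-1}{2\pi^2n}+O(n^{-2})$ for large $n$.
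\end{proof}

We use integrality only through congruences and the following observation.

\begin{lemma}\label{lem:rank}
Fix $\eta>0$ and positive integers $J$ and $m>J(1+1/\eta)$. Let $N=N_0+E$ be an integer matrix, where $N_0$ has rank at most $J$ and entries $O(R)$, and $E$ has entries $O(R^{-\eta})$. If $R$ is large then $N$ has rank less than $m$.
\end{lemma}

\begin{proof}
Expand an $m\times m$ minor of $N$ by linearity in the columns. Terms with more than $J$ columns from $N_0$ vanish, and the others are $O(R^{J-(m-J)\eta})=o(1)$. The minor is an integer, so it is zero.
\end{proof}

A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ sets $\{P>0\}$ with $\deg P\le D$. The coefficients of the polynomials are arbitrary real numbers. The complexity of a map is that of its graph. We need the following standard facts. The numbers of pieces and the complexities that occur are bounded in terms of the complexity of the input, the ambient dimension and, in (S3), the number $r$.
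\begin{enumerate}[label=(S\arabic*)]
\item Sets defined from semialgebraic sets by a fixed first-order formula are semialgebraic. If $\dim M\le k$ then $\dim(\overline M\setminus M)<k$, and if $U\subset\R^k$ then $\dim\partial U<k$. The domain of a semialgebraic $C^1$ map splits into finitely many $C^1$ submanifolds on each of which the map has constant rank. See \cite{BCR}.
\item A set $M\subset\R^d$ of dimension at most $k$ is the union of a set of dimension less than $k$ and finitely many graphs. Here a \emph{graph} is a set which, after a permutation of the coordinates, has the form $\Gamma(\Omega)$, where $\Omega\subset\R^k$ is open and $\Gamma(w)=(w,g(w))$ is a semialgebraic $C^1$ map with $\|d\Gamma\|\lesssim_d1$. See \cite{Kur}. (Sort the smooth points by the largest Pl\"ucker coordinate of the tangent space and apply cell decomposition.)
\item (Yomdin--Gromov lemma \cite{Gro,Bur,BN}.) For every $r\ge1$, a set $M\subset[0,1]^n$ of dimension $k$ is covered by the images of finitely many semialgebraic maps $(0,1)^k\to M$ of $C^r$ norm at most $1$.
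\end{enumerate}

\begin{lemma}\label{lem:limit}
A sequence of semialgebraic maps on $(0,1)^k$ of bounded complexity and bounded $C^r$ norm has a subsequence which converges in $C^{r-1}([0,1]^k)$ to a semialgebraic map.
\end{lemma}

\begin{proof}
The maps extend to the closed cube, and a convergent subsequence exists by the Arzel\`a--Ascoli theorem. Each coordinate $g_n$ of the $n$-th map satisfies an identity $P_n(p,g_n(p))=0$ with $P_n\neq0$ of bounded degree. Normalizing the coefficients and passing to the limit, we get $P(p,g(p))=0$ for the limit $g$ and some $P\ne0$, which we may take square-free. Remove the points $p$ where the leading coefficient or the discriminant of $P(p,\cdot)$ vanishes. On each of the finitely many remaining components, the continuous function $g$ is one of the ordered real roots of $P(p,\cdot)$, so it is semialgebraic there. The graph of $g$ is the closure of the union of these pieces.
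\end{proof}

The next two statements provide the lower bound for the rank in (i).

\begin{lemma}\label{lem:secant}
Let $\gamma:[0,1]^k\to\R^d$ be a semialgebraic $C^1$ map, and let $\mu$ be a probability measure on $[0,1]^k$ such that $\gamma_*\mu$ has no atoms. Then there are points $q_j\to q$ in $\supp\mu$ and a vector $v\in\R^k$ such that $\gamma(q_j)\ne\gamma(q)$ and
\[
\frac{\gamma(q_j)-\gamma(q)}{|\gamma(q_j)-\gamma(q)|}\longrightarrow d\gamma_q(v).
\]
\end{lemma}

\begin{proof}
By (S1) there is a submanifold $\Sigma$ with $\mu(\Sigma)>0$ on which $\gamma$ has constant rank. Choose $q\in\Sigma$ such that every neighbourhood of $q$ meets $\Sigma$ in positive measure. The fibre of $\gamma$ through $q$ is $\mu$-null, so there are $q_j\to q$ in $\Sigma\cap\supp\mu$ with $\gamma(q_j)\ne\gamma(q)$. Pass to a subsequence along which the secant directions converge. By the constant rank theorem, $\gamma$ maps a neighbourhood of $q$ in $\Sigma$ into a $C^1$ submanifold with tangent space $d\gamma_q(T_q\Sigma)$ at $\gamma(q)$. The limit of the secant directions lies in this space.
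\end{proof}

\begin{prop}\label{prop:hankel}
Let $\gamma,\mu$ be as in Lemma \ref{lem:secant}. Suppose that $\gamma$ and $f_1,f_2:[0,1]^k\to\R^d$ are $C^{2m}$, and that $f_1,f_2$ are linearly independent at every point. Then there are $f\in\{f_1,f_2\}$, $v\in\R^k$ and $p,q\in\supp\mu$ with $\gamma(p)\ne\gamma(q)$ such that the kernel
\[
\mc H(p,q)=H(\gamma(p)-\gamma(q))[f(p),f(q)]
\]
satisfies $\det\big(\partial_1^a\partial_2^b\mc H(p,q)\big)_{0\le a,b<m}\ne0$. Here $\partial_1$ and $\partial_2$ denote differentiation in the direction $v$ in the first and in the second variable.
\end{prop}

\begin{proof}
Extend the maps to $C^{2m}$ maps on a neighbourhood of the cube. Take $q_j,q,v$ from Lemma \ref{lem:secant}, and put $e=d\gamma_q(v)$ and $t_j=|\gamma(q_j)-\gamma(q)|$. Choose $f\in\{f_1,f_2\}$ so that $f(q)$ is not parallel to the unit vector $e$. Then $c=H(e)[f(q),f(q)]>0$ by \eqref{eq:hess}. As functions of $(\tau,\tau')\in[-\frac14,\frac14]^2$, we have in $C^{2m}$
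\[
\frac{\gamma(q_j+t_j\tau v)-\gamma(q+t_j\tau'v)}{t_j}\longrightarrow(1+\tau-\tau')e,
\]
while $f(q_j+t_j\tau v)$ and $f(q+t_j\tau'v)$ tend to the constant $f(q)$. By homogeneity of $H$,
\[
t_j\,\mc H(q_j+t_j\tau v,\ q+t_j\tau'v)\longrightarrow\frac{c}{1+\tau-\tau'}
\]
in $C^{2m}$. Differentiating at the origin gives
\[
t_j^{1+a+b}\,\partial_1^a\partial_2^b\mc H(q_j,q)\longrightarrow c\,(-1)^a(a+b)!\qquad(0\le a,b<m).
\]
The matrix $((a+b)!)$ is the Gram matrix of $1,x,\dots,x^{m-1}$ in $L^2([0,\infty),e^{-x}dx)$, so it is invertible. Thus we can take $p=q_j$ with $j$ large.
\end{proof}

\section{Proof of Theorem \ref{thm}}

Put $\beta=0$ if $d\not\equiv1\pmod4$ or $K$ is a ball, and $\beta=1$ otherwise. All cubes below are closed and axis-parallel. Theorem \ref{thm} is the case $M=\R^d$ of the following statement.

\begin{prop}\label{prop:main}
For $0\le k\le d$ and $\eps\in(0,1)$ there is $C=C(d,k,\eps)\ge0$ with the following property. Let $A$ be orthogonal for $K$, let $Q$ be a cube of side $R\ge1$, and let $M\subset\R^d$ be a semialgebraic set of dimension at most $k$ and complexity at most $D$. Then the set $Y$ of points of $A\cap Q$ which are at distance at most $R^{-C}$ from some point of $M$ satisfies $|Y|\lesssim_{K,D,\eps}R^{\beta+\eps}$.
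\end{prop}

It is important that $C$ does not depend on $D$. We argue by induction on $k$. If $k=0$ then $M$ has $O_D(1)$ points, and the claim holds because $A$ is separated. If $k=1$ and $\beta=1$, then by (S3) the part of $M$ within distance $1$ of $Q$ is covered by $O_D(R)$ unit balls, and the claim follows in the same way.

In the remaining cases let $C_1=C(d,k-1,\eps/2)$, and put
\[
s=\beta+\eps,\qquad\delta=\frac{\eps}{4d},\qquad J=\lceil3/\delta\rceil.
\]
Fix an even integer $m>J^d(1+2/\eps)$, and put
\[
r=m^2+1,\qquad C=(C_1+2)(m^2+m)+2.
\]
Suppose that the claim fails for some $D$. Then there is a sequence of triples $(A,Q,M)$ with $|Y|/R^s\to\infty$. We pass to subsequences freely, and from now on implied constants and bounds on complexity are uniform along the sequence.

\parag{Choosing a scale and a chart.}
Among the subcubes $Q'\subset Q$ of side $L\in[1,R]$, choose one that maximizes $|Y\cap Q'|L^{-s}$. This maximum tends to infinity, and $|Y\cap Q'|\lesssim L^d$, so $L\to\infty$. Since $R^{-C}\le L^{-C}$, we may replace $Q,R,Y$ by $Q',L,Y\cap Q'$.

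Now translate and dilate so that $Q$ becomes $[0,1]^d$. Let $X$ be the image of $Y$, and write $M$ for the part of the image of $M$ inside $[-1,2]^d$. The points of $X$ are $\gtrsim1/R$ apart, and $\widehat1_K(R(x-y))=0$ for $x\ne y\in X$. By maximality,
\begin{equation}\label{eq:frost}
|X|\gtrsim R^s,\qquad|X\cap Q''|\lesssim u^s|X|\quad\text{for every cube $Q''$ of side }u\ge1/R.
\end{equation}
These properties survive when $X$ is replaced by a positive proportion of its points. For each $x\in X$ choose $x^*\in M$ with $|x-x^*|\le R^{-C}$.

Put $\rho=R^{-C_1-2}$. The induction hypothesis gives the following.
\begin{itemize}
\item[$(*)$] If $M'$ has bounded complexity and dimension less than $k$, then there are $O(R^{s-\eps/2})$ points $x\in X$ for which $x^*$ is within $O(\rho)$ of $M'$.
\end{itemize}
By (S2) and $(*)$, after keeping a positive proportion of $X$ and permuting the coordinates, we may assume that $M=\Gamma(\Omega)$ is a graph. Write $x^*=\Gamma(w_x)$. We will use $(*)$ in the following form.
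\begin{itemize}
\item[$(**)$] If $U\subset\Omega$ has bounded complexity, then there are $O(R^{s-\eps/2})$ points $x\in X$ with $w_x\in U$ and $B(w_x,3\rho)\not\subset U$.
\end{itemize}
Indeed, for such an $x$, move along the segment from $w_x$ to the nearest point of $\partial U$. Apart from its endpoint this segment lies in $U$, and $d\Gamma$ is bounded on it. So $x^*$ is within $O(\rho)$ of $\Gamma(\Omega\cap\partial U)\cup(\overline M\setminus M)$, which has dimension less than $k$ by (S1).

Let $\Omega'=\{w:B(w,3\rho)\subset\Omega\}$. By $(**)$ we may assume that $w_x\in\Omega'$ for all $x\in X$. If $k\ge2$, define for $w\in\Omega'$ the secant vectors
\[
F_i(w)=\frac{\Gamma(w+\rho e_i)-\Gamma(w)}{\rho},\qquad i=1,2,
\]
where $e_1,\dots,e_k$ is the standard basis of $\R^k$. They are bounded, and the projection of $F_i$ to the first $k$ coordinates is $e_i$. Apply (S3), after a fixed rescaling, to the bounded set
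\[
\{(\Gamma(w),F_1(w),F_2(w)):w\in\Omega'\}.
\]
If $k=1$, we omit $F_1,F_2$ here and below. Keeping the most popular chart and a positive proportion of $X$, we obtain a map $(\gamma_R,f_{1,R},f_{2,R})$ on $(0,1)^k$, of bounded complexity and bounded $C^r$ norm, and parameters $p_x\in(0,1)^k$ with $\gamma_R(p_x)=x^*$ for $x\in X$. If $w(p)$ denotes the first $k$ coordinates of $\gamma_R(p)$, then
\begin{equation}\label{eq:chart}
\gamma_R(p)=\Gamma(w(p)),\qquad\gamma_R(p)+\rho f_{i,R}(p)=\Gamma(w(p)+\rho e_i).
\end{equation}

By Lemma \ref{lem:limit} we may assume that the charts converge in $C^{r-1}$ to a semialgebraic map $(\gamma,f_1,f_2)$. The vectors $f_1,f_2$ project to $e_1,e_2$, so they are independent. We may also assume that the uniform probability measures on $\{p_x\}_{x\in X}$ converge weakly to a measure $\mu$. By \eqref{eq:frost}, $\gamma_*\mu$ gives mass $O(u^s)$ to each ball of radius $u$, so it has no atoms.

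Let $V$ be a fixed box in $[0,1]^k$ which is a relative neighbourhood of a point of $\supp\mu$. For large $R$ it contains a positive proportion of the parameters. By the pigeonhole principle there is a set $S\subset X$ with
\begin{equation}\label{eq:cluster}
|S|\gtrsim R^{s-k\delta}\ge R^{s-\eps/4}
\end{equation}
whose parameters lie in $V$ and in a cube of side $R^{-\delta}$. We call $S$ a \emph{cluster} in $V$. Its diameter is $O(R^{-\delta})$.

\parag{The case of a curve.}
Suppose that $k=1$ and $\beta=0$. Lemma \ref{lem:secant} gives $q_0\in\supp\mu$ with $\gamma'(q_0)\ne0$. Choose an interval $V$ around $q_0$ on which $|\gamma_R'-\gamma'(q_0)|\le\frac12|\gamma'(q_0)|$ for large $R$, and let $S$ be a cluster in $V$. Then $|x-y|\sim|p_x-p_y|$ for $x,y\in S$. Order $S$ by the parameter and keep every $\lceil R^{\eps/2}\rceil$-th point. This gives a set $S'$ with $|S'|\gtrsim R^{\eps/4}$ and $R|x-y|\gtrsim R^{\eps/2}$ for $x\ne y\in S'$.

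Define matrices indexed by $S'$, with zero diagonal, by
\[
N_{xy}=\sgn(p_x-p_y)\,\Phi(R(x-y)),\qquad E_{xy}=\sgn(p_x-p_y)\,\sigma(R(x-y)).
\]
By Lemma \ref{lem:zeros}, $N$ is an integer matrix and $E_{xy}=O(R^{-\eps/2})$. Since $\phi$ is a norm, we have
\[
N_{xy}=R\,G(p_x,p_y)+E_{xy}+O(R^{1-C}),
\]
where
\begin{align*}
G(p,q)&=\sgn(p-q)\,\phi(\gamma_R(p)-\gamma_R(q))\\
&=(p-q)\,\phi\Big(\int_0^1\gamma_R'(q+\tau(p-q))\,d\tau\Big).
\end{align*}
The integral stays away from $0$, so $G$ is bounded in $C^{r-1}(V\times V)$, including on the diagonal. The parameters $p_x$ lie in an interval of length $R^{-\delta}$. Replacing $G$ by its Taylor polynomial of degree $J-1$ in the first variable, we get
\begin{equation}\label{eq:N}
N_{xy}=(N_0)_{xy}+E_{xy}+O(R^{-2}),
\end{equation}
where $N_0$ has rank at most $J$ and entries $O(R)$. By Lemma \ref{lem:rank}, the rank of $N$ is less than $m$.

If $d\not\equiv1\pmod4$, then either $N$ or $N/2$ has odd entries off the diagonal and zeros on it. As $m$ is even, the square of any principal $m\times m$ submatrix of this matrix is the identity modulo $2$. So the rank is at least $m$, a contradiction.

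Suppose instead that $K$ is a ball. The gaps between consecutive parameters of $S'$ fall into $O(\log R)$ dyadic classes. Hence for some $g=g(R)\le1$, the number of gaps with length in $[g,2g]$ tends to infinity. Fix a large integer $B$ and take every $B$-th of these gaps. We obtain pairs $x_a,y_a\in S'$, $1\le a\le m+J$, with $|x_a-y_a|\sim g$ and $|x_a-y_b|\gtrsim Bg$ for $a\ne b$.

Consider the submatrix of $N-N_0$ with rows $x_a$ and columns $y_b$. By \eqref{eq:N} and Lemma \ref{lem:zeros}, its diagonal entries have absolute value $\sim(Rg)^{-1}\ge R^{-1}$, and its other entries are $O((BRg)^{-1}+R^{-2})$. For large $B$ and $R$ it is strictly diagonally dominant, so it has rank $m+J$. Then $N$ has rank at least $m$, which is again a contradiction.

\parag{The case of dimension at least two.}
Now let $k\ge2$. Apply Proposition \ref{prop:hankel} to obtain $f=f_i$, $v$, $\mc H$ and two points of $\supp\mu$, and write $f_R=f_{i,R}$. By continuity, these two points have box neighbourhoods $V,V'$ such that $\gamma(V)$ and $\gamma(V')$ are a positive distance apart and
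\begin{equation}\label{eq:lower}
\Big|\det\big(\partial_1^{a-1}\partial_2^{b-1}\mc H(p_a,q_b)\big)_{1\le a,b\le m}\Big|\gtrsim1
\end{equation}
for all $p_1,\dots,p_m\in V$ and $q_1,\dots,q_m\in V'$. Let $S$ and $T$ be clusters in $V$ and $V'$.

Put $\Phi_R(\xi)=R^{-1}\Phi(R\xi)$. By Lemma \ref{lem:zeros}, $\Phi_R\to\phi$ with all derivatives on compact subsets of $\R^d\setminus\{0\}$. The matrix $(R\,\Phi_R(x-y))_{x\in S,y\in T}$ has integer entries. Taylor expansion in $x$ to degree $J-1$ writes it as a matrix of rank at most $J^d$ with entries $O(R)$, plus a matrix with entries $O(R^{1-\delta J})=O(R^{-2})$. By Lemma \ref{lem:rank}, the function
\[
\Delta(x_1,\dots,x_m,y_1,\dots,y_m)=\det\big(\Phi_R(x_a-y_b)\big)_{1\le a,b\le m}
\]
vanishes on $S^m\times T^m$.

We first show that $\Delta$ is very small on an open piece of $M^{2m}$. Let $P$ be the Taylor polynomial of $\Delta$ of degree $\lceil C/\delta\rceil$ at some point of $S^m\times T^m$. Then $|\Delta-P|\lesssim R^{-C}$ within distance $O(R^{-\delta})$ of that point. The set
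\[
Z_0=\big\{(w_1,\dots,w_{2m})\in\Omega^{2m}:\ |P(\Gamma(w_1),\dots,\Gamma(w_{2m}))|\le R^{1-C}\big\}
\]
has bounded complexity. For large $R$ it contains the whole grid
\[
\mc G=\{(w_{x_1},\dots,w_{x_m},w_{y_1},\dots,w_{y_m}):\ x_a\in S,\ y_b\in T\}.
\]

For $1\le j\le2m$, let $Z_j$ be the set of tuples which stay in $Z_{j-1}$ when the entry $w_j$ is replaced by any point of $B(w_j,3\rho)$. These sets also have bounded complexity. Fix all entries except the $j$-th and apply $(**)$ to the corresponding fibre of $Z_{j-1}$. Comparing with \eqref{eq:cluster}, we see that $Z_{j-1}\setminus Z_j$ contains only an $O(R^{-\eps/4})$ proportion of $\mc G$. So some tuple of $\mc G$ lies in $Z_{2m}$. Fix the corresponding points $x_a\in S$ and $y_b\in T$. Then
\begin{equation}\label{eq:small}
|\Delta(\Gamma(w_1),\dots,\Gamma(w_{2m}))|\lesssim R^{1-C}
\end{equation}
whenever $w_a\in B(w_{x_a},3\rho)$ and $w_{m+b}\in B(w_{y_b},3\rho)$ for all $a,b\le m$.

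Next we take differences in the direction $f_R$. For $p\in V$ and $q\in V'$ put
\begin{align*}
\xi_{\tau,\tau'}&=\gamma_R(p)+\tau\rho f_R(p)-\gamma_R(q)-\tau'\rho f_R(q),\\
\mc H_R(p,q)&=\int_0^1\!\!\int_0^1\nabla^2\Phi_R(\xi_{\tau,\tau'})[f_R(p),f_R(q)]\,d\tau\,d\tau'.
\end{align*}
The functions $\mc H_R$ are bounded in $C^r$ and converge to $\mc H$ in $C^{r-1}$. Moreover,
\[
-\rho^2\mc H_R(p,q)=\Phi_R(\xi_{1,1})-\Phi_R(\xi_{1,0})-\Phi_R(\xi_{0,1})+\Phi_R(\xi_{0,0}).
\]
Let
\[
W(p_1,\dots,p_m,q_1,\dots,q_m)=\det\big(\mc H_R(p_a,q_b)\big)_{1\le a,b\le m}.
\]
By linearity in the rows and columns, $\rho^{2m}W$ is a signed sum of $4^m$ values of $\Delta$. By \eqref{eq:chart}, these are values at points of $M^{2m}$. The map $p\mapsto w(p)$ has bounded Lipschitz constant. So if $|p_a-p_{x_a}|$ and $|q_b-p_{y_b}|$ are at most $c\rho$ for a small constant $c>0$, then \eqref{eq:small} applies to each of these values. Hence
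\[
|W|\lesssim\rho^{-2m}R^{1-C}
\]
on some cube of side $\sim\rho$ inside $V^m\times(V')^m$.

Let $t=m(m-1)$, so that $t+1\le r$. On this cube, $W$ differs from its Taylor polynomial of degree $t$ at the centre by $O(\rho^{t+1})$. All norms on the space of polynomials of degree at most $t$ are equivalent. After rescaling the cube, it follows that every derivative of $W$ of order $t$ at the centre is
\[
O\big(\rho^{-t-2m}R^{1-C}+\rho\big)=O(R^{-1}),
\]
by the choice of $C$. Differentiate $W$ in the direction $v$, $a-1$ times in each $p_a$ and $b-1$ times in each $q_b$. The total order is $t$, and the result is
\[
\det\big(\partial_1^{a-1}\partial_2^{b-1}\mc H_R(p_a,q_b)\big)_{1\le a,b\le m}.
\]
Since $\mc H_R\to\mc H$ in $C^{r-1}$, this determinant is bounded away from zero by \eqref{eq:lower}. This contradiction proves Proposition \ref{prop:main} and Theorem \ref{thm}. \qed

\section{Proof of Theorem \ref{thm2}}

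We first choose sets whose differences all point in well separated directions. For $j\ge1$ let $n=n_j=\lceil\psi(2^{j+1})\rceil+1$, so that $n_j=2^{o(j)}$. For $1\le i\le n$ put
\[
u_i=\frac{i+2ni^2}{6n^3}\in\Big(0,\frac12\Big],\qquad
a_i=2^j\Big(u_i,\ \frac{u_i}{j+1}+\frac{u_i^2}{j(j+1)},\ 0,\dots,0\Big).
\]
Let $A_j=\{a_1,\dots,a_n\}\subset[0,2^j]^d$. If $2^j\le R<2^{j+1}$, then $A_j\subset[-R,R]^d$ and $|A_j|\ge\psi(R)$. So it suffices to find a body for which all the sets $A_j$ with $j\ge j_0$ are orthogonal.

For $i>l$, the vector $a_i-a_l$ has length at least $2^j/(6n^3)=2^{j-o(j)}$ and slope
\[
\frac1{j+1}+\frac{u_i+u_l}{j(j+1)}.
\]
The integer $6n^3(u_i+u_l)=(i+l)+2n(i^2+l^2)$ lies strictly between $0$ and $6n^3$. It determines $i+l$ and $i^2+l^2$, and hence the pair $\{i,l\}$. So these slopes lie in $(\frac1{j+1},\frac1j)$, and their distances from each other and from the endpoints are at least
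\[
\theta_j=\frac1{6n_j^3\,j(j+1)}=2^{-o(j)}.
\]

Let $\Xi$ be the set of all these difference vectors with $j\ge j_0$. For each $\zeta\in\Xi$ coming from $A_j$, choose an even smooth function $\chi_\zeta$ on $S^{d-1}$ with $\chi_\zeta(\zeta/|\zeta|)=1$ and $\|\chi_\zeta\|_{C^l}\lesssim_l\theta_j^{-l}$ for all $l$, supported within $c\theta_j$ of $\pm\zeta/|\zeta|$. For a small absolute constant $c$ the supports are pairwise disjoint.

Choose $\tau_\zeta\in[0,1)$ with $|\zeta|+\tau_\zeta\in\frac{d+1}8+\Z$, and let $I_\zeta=[\tau_\zeta,\tau_\zeta+\frac12]$. For $t\in\mc I=\prod_{\zeta\in\Xi}I_\zeta$ define
\[
h_t(\xi)=|\xi|\Big(1+\sum_{\zeta\in\Xi}\frac{t_\zeta}{|\zeta|}\,\chi_\zeta\Big(\frac{\xi}{|\xi|}\Big)\Big).
\]
For each fixed $l$, the terms coming from $A_j$ contribute at most $2^{-j+o(j)}$ to the $C^l$ norm of the sum. So the series converges in $C^\infty(S^{d-1})$, uniformly in $t$, and its sum tends to zero in $C^\infty$ as $j_0\to\infty$. For large $j_0$, therefore, $h_t$ is the support function of a symmetric smooth body $K_t$ which is as close to the unit ball as we like. The estimates \eqref{eq:sp} hold for these bodies uniformly in $t$ and $j_0$.

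The function $\widehat1_{K_t}$ is real, and $h_t(\zeta)=|\zeta|+t_\zeta$ for $\zeta\in\Xi$. By \eqref{eq:sp}, $\widehat1_{K_t}(\zeta)$ is a positive multiple of
\[
\cos\big(2\pi(t_\zeta-\tau_\zeta)\big)+O(|\zeta|^{-1}).
\]
If $j_0$ is large, it is therefore positive when $t_\zeta$ is the left endpoint of $I_\zeta$ and negative when $t_\zeta$ is the right endpoint, whatever the other coordinates of $t$ are.

Let $\pi_\zeta:\R\to I_\zeta$ be the nearest point map, and consider the map
\[
t\longmapsto\Big(\pi_\zeta\big(t_\zeta+\widehat1_{K_t}(\zeta)\big)\Big)_{\zeta\in\Xi}
\]
from $\mc I$ to itself. The set $\mc I$ is convex and compact in the product topology. The map is continuous, because the series for $h_t$ converges uniformly. By the Schauder--Tychonoff theorem it has a fixed point $t$. The sign conditions show that no $t_\zeta$ is an endpoint of $I_\zeta$, and so $\widehat1_{K_t}(\zeta)=0$ for all $\zeta\in\Xi$. Thus every $A_j$ with $j\ge j_0$ is orthogonal for $K_t$. \qed

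\parag{Remark.} The proof of Theorem \ref{thm} uses compactness and gives no explicit constants. On the other hand, it uses the body only through \eqref{eq:hess}, Lemma \ref{lem:zeros} and the separation of $A$, and so it also applies with $\sigma=0$. Thus, for any norm on $\R^d$ whose unit ball is a smooth body, a subset of $[-R,R]^d$ with odd pairwise distances has $O_\eps(R^\eps)$ points, and one with integer distances has $O_\eps(R^{1+\eps})$ points. The construction in Theorem \ref{thm2} relies on bump functions. It would be interesting to know whether a polylogarithmic bound holds for planar bodies with real analytic boundary.

\end{document}
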